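\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\wt}{\widetilde}
\newcommand{\an}{\mathrm{an}}
\newcommand{\val}{\mathrm{val}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

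\title[Degenerations of rationally connected varieties]{Skeleta, fixed points, and degenerations of rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every degeneration of a separably rationally connected variety contains a geometrically irreducible subvariety, when the base is a discrete valuation ring of characteristic $p$ or an unramified one of mixed characteristic. For these rings, this answers a question of Koll\'ar and removes from a theorem of Starr the hypothesis that the residue field contain $\overline{\F}_p$. The main step is that the geometric part of the Galois group has a rationally acyclic fixed locus on a Berkovich skeleton. As an application, such degenerations have rational points over every perfect pseudo algebraically closed field of characteristic $p$.
\end{abstract}

\maketitle

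\section{Introduction}\label{sec:intro}

In \cite{Kol07}, Koll\'ar proves that a degeneration of Fano varieties over a field $k$ of characteristic $0$ contains a geometrically irreducible $k$-subvariety. He deduces the characteristic $0$ case of the conjecture of Ax \cite{Ax68} that perfect pseudo algebraically closed (PAC) fields are $C_1$. He also asks whether, over an arbitrary field, degenerations of smooth rationally connected varieties contain such a subvariety. Hogadi--Xu \cite{HX09} answer this question in characteristic $0$. Both proofs use resolution of singularities and vanishing theorems which are not available in characteristic $p$.

In residue characteristic $p$, two complementary cases are known. When $k$ is finite, Esnault \cite{Esn06} shows that the number of points on the special fiber of a regular model is $1$ modulo $\#k$. When $k\supset\overline{\F}_p$, Starr \cite{Sta06} finds a geometrically irreducible subvariety in any degeneration of separably rationally connected varieties, using the theorem of Graber--Harris--Starr and de Jong--Starr \cite{GHS03,dJS03}. Over a general field of characteristic $p$, he obtains results in \cite{Sta17} under the stronger hypothesis of rational simple connectedness. We refer to \cite{Kar24} for a recent discussion of this circle of problems.

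In the present work, we treat arbitrary residue fields of characteristic $p$. We say that a discrete valuation ring $R$ is \emph{prime regular} if its completion contains a complete discrete valuation ring $\Lambda$ with finite residue field and the same uniformizer. We borrow the term from \cite{Sta17}. Every discrete valuation ring of characteristic $p$ is prime regular, and so is every one with uniformizer $p$.

\begin{theorem}\label{thm:main}
Let $R$ be a prime regular discrete valuation ring with residue field $k$. Let $\cX$ be a proper $R$-scheme whose generic fiber is smooth, projective, and separably rationally connected. Then $\cX_k$ contains a geometrically irreducible closed $k$-subvariety.
\end{theorem}

\begin{remark}
Nothing is assumed about the singularities of $\cX$. In mixed characteristic, the hypothesis on the generic fiber is that it be rationally connected, so all smooth Fano varieties are allowed. We do not treat ramified rings of mixed characteristic which are not prime regular. Unlike \cite{HX09}, we do not show that the subvariety can be chosen to be rationally connected.
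\end{remark}

\begin{corollary}\label{cor:pac}
Let $k$ be a perfect PAC field of characteristic $p$.
\begin{enumerate}
\item Every scheme $\cX_k$ as in Theorem \ref{thm:main} has a $k$-point.
\item Homogeneous forms $f_1,\dots,f_s\in k[x_0,\dots,x_n]$ of positive degrees with $\sum\deg f_i\le n$ have a common nontrivial zero in $k$. In particular, $k$ is $C_1$.
\end{enumerate}
\end{corollary}

To prove Theorem \ref{thm:main}, we look for a fixed point of a Galois group on a skeleton $\Sigma$ of the Berkovich space of the generic fiber. This group is an extension of a cyclic group, generated by Frobenius, by a geometric group $H$. Starr's method gives a point of the fixed locus $\Sigma^H$. We prove that $\Sigma^H$ has the rational cohomology of a point (Theorem \ref{thm:acyclic}). The Lefschetz trace formula for Frobenius then plays the part of Esnault's point count.

Acyclicity is proved by moving two fixed points together. We regard them as two sections over a curve, join the sections by $N$ rational curves, and deform the result to a double cover of the curve depending on parameters $u_1,\dots,u_N$. Over the open unit polydisc, the two sheets give two $H$-fixed points. On the boundary of the polydisc these points coincide. A Lefschetz-type vanishing result then shows that the two sheets induce the same map on cohomology in degrees less than $N$.

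The paper is arranged as follows. Section \ref{sec:valued} gives background on valued fields and skeleta. In Section \ref{sec:rc}, we recall results on rationally connected varieties and construct the double covers. Section \ref{sec:curves} contains the reduction to curves, and Section \ref{sec:vanishing} the vanishing result. The theorems are proved in Section \ref{sec:fixed}.

\section{Valued fields and skeleta}\label{sec:valued}

Absolute values are real-valued and non-archimedean. The residue field of a valued field $F$ is denoted by $\wt F$. For a scheme $S$, we let $S^{\val}$ be the set of pairs consisting of a point of $S$ and an absolute value on its residue field, with the Berkovich topology. If $S$ is defined over a valued field, then $S^{\an}\subset S^{\val}$ consists of the pairs extending the given absolute value.

Cohomology of topological spaces is sheaf cohomology with coefficients in $\Q$. We use three standard facts about compact Hausdorff spaces: cohomology turns cofiltered limits into colimits, it satisfies proper base change, and it injects under pullback from a quotient by a finite group.

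\subsection{Gauss variables}

\begin{definition}
Elements $T=(T_1,\dots,T_e)$ of a valued extension of $F$ are \emph{Gauss variables over $F$ of radii $\rho$} if $|\sum a_\nu T^\nu|=\max|a_\nu|\rho^\nu$ for all polynomials over $F$. The radii are $1$ unless we say otherwise, and $F\{T\}$ denotes the completion of $F(T)$. A valued extension of an algebraically closed valued field $\Omega$ is \emph{of Gauss type} if it is finite over $\Omega(T)$ for some Gauss variables $T$.
\end{definition}

\begin{proposition}[Grauert--Remmert, {\cite[\S5.3]{BGR}}]\label{prop:stable}
If $\Omega$ is algebraically closed, then the degree of every finite extension of $\Omega\{T\}$ equals the degree of its residue field extension.
\end{proposition}

\begin{lemma}\label{lem:base}
Let $\Omega$ be algebraically closed, let $F$ be a valued field which is finite over $\Omega(T)$ with $T$ Gauss, and let $\Omega'$ be a valued extension of $\Omega$. There is a unique absolute value on $\Frac(F\otimes_\Omega\Omega')$ which extends those of $F$ and $\Omega'$ and for which $T$ is Gauss over $\Omega'$. Its residue field is $\Frac(\wt F\otimes_{\wt\Omega}\wt\Omega')$.
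\end{lemma}

\begin{proof}
Let $B$ be the completion of $F$. The absolute values in question correspond to the maximal ideals of $B'=B\otimes_{\Omega\{T\}}\Omega'\{T\}$. By Proposition \ref{prop:stable}, $B$ has an orthonormal basis over $\Omega\{T\}$. The maximum norm in this basis is an algebra norm on $B'$, with reduction $\wt F\otimes_{\wt\Omega(T)}\wt\Omega'(T)$. This reduction is a field because $\wt\Omega$ is algebraically closed. Hence the norm is multiplicative, and $B'$ is a field with the stated residue field.
\end{proof}

\subsection{Known results on skeleta}

The next statement combines de Jong's Galois alterations with Berkovich's skeleta of polystable fibrations.

\begin{proposition}\cite{dJ97,Ber99}\label{prop:skeleton}
Let $K$ be the fraction field of an excellent discrete valuation ring, and let $X$ be a smooth, projective, geometrically integral $K$-variety of dimension $n$. After replacing $K$ by a finite extension inside its henselization, there exist
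\begin{itemize}
\item a finite Galois extension $L/K$, with group $G$, to which the absolute value extends uniquely,
\item a projective $K$-variety $P$ birational to $X$, and a finite set $M_0\subset K(X)^\times$,
\item a finite polyhedron $\Sigma$ with a simplicial action of $G$,
\end{itemize}
with the following properties. For every valued extension $L'$ of $L$, there are an embedding $\Sigma\subset P_{L'}^{\an}$ and a continuous retraction $r\colon P_{L'}^{\an}\to\Sigma$ such that:
\begin{enumerate}
\item both are equivariant for the isometric $K$-automorphisms of $L'$, which act on $\Sigma$ through $G$;
\item every $x\in\Sigma$ is an absolute value on $L'(X)$ for which some $n$ elements of $M_0$ are Gauss variables over $L'$, of some radii.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Theorem 5.9]{dJ97} (see also \cite[Lemma 9.2]{Ber99}), there is a projective alteration $X'\to X$ with an action of a finite group $\Gamma$ such that $K(X')^\Gamma/K(X)$ is purely inseparable. Moreover, over a finite extension of $K$, the variety $X'$ is the generic fiber of a $\Gamma$-equivariant polystable fibration by generically smooth curves. The quotient $X'/\Gamma$ is finite and radicial over a birational model $P$ of $X$. Indeed, one takes for $P$ the normalization in $K(X)$ of the image of a high relative Frobenius of $X'/\Gamma$. Hence $P^{\an}_{L'}=(X'_{L'})^{\an}/\Gamma$.

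By \cite[\S8]{Ber99}, the space $(X'_{L'})^{\an}$ retracts functorially onto a skeleton, which is the realization of a finite polysimplicial set. If $L$ is large enough, this skeleton does not depend on $L'$. We let $\Sigma$ be its quotient by $\Gamma$, suitably subdivided. This gives (1).

The fibration is covered by finitely many \'etale charts. In each chart, the points of the skeleton are those for which $n$ coordinate functions are Gauss variables of some radii. Let $M_0$ be the set of nonzero coefficients of the minimal polynomials over $K(X)$ of all these coordinates. In the graded ring of an absolute value, the initial form of a root of a polynomial is algebraic over the initial forms of the coefficients. We can therefore choose $n$ elements of $M_0$ whose initial forms are algebraically independent over the graded ring of $L'$. This is (2).
\end{proof}

\section{Rationally connected varieties}\label{sec:rc}

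A smooth, projective, geometrically connected variety is \emph{separably rationally connected} if it contains a very free rational curve over the algebraic closure. This condition is open in smooth projective families. Over an algebraically closed field, any two points of such a variety are joined by a very free curve \cite[IV.3]{Kol96}.

Throughout this section, $E$ is an algebraically closed field, $C$ is a smooth projective curve over $E$ with function field $F$, and $X$ is a smooth, projective, separably rationally connected $F$-variety.

\subsection{Known results on sections}

By N\'eron smoothening \cite[\S3.1]{BLR}, any projective model of $X$ over $C$ can be modified in its singular fibers so that all sections lie in the smooth locus. We let $\cX\to C$ be such a model.

\begin{proposition}\cite{dJS03}, \cite[II.7.9, II.7.10.1, IV.6.10]{Kol96}\label{prop:sections}
\begin{enumerate}
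\item The set $X(F)$ is Zariski dense in $X$.
\item Let $s\in X(F)$ and let $D$ be an effective divisor on $C$. There are a smooth pointed curve $(\Gamma,o)$ and a rational map $C\times\Gamma\dashrightarrow\cX$ over $C$ which is defined and equal to $s$ at the generic point of $C\times\{o\}$, and whose restriction $s_\gamma$ to a general $C\times\{\gamma\}$ satisfies $H^1(C,s_\gamma^*T_{\cX/C}(-D))=0$.
\end{enumerate}
\end{proposition}

Part (2) is the smoothing of combs of Koll\'ar--Miyaoka--Mori. Part (1) follows from it and from the existence of one section, which is the main theorem of \cite{dJS03}.

\subsection{Joining two sections}

Fix a nonconstant $t\in F$ and distinct $a_1,\dots,a_N\in E$. Assume that $t\colon C\to\P^1$ is \'etale above every $a_j$, and that the fibers of $\cX$ at the points of $t^{-1}(a_j)$ are smooth and separably rationally connected. Let $u_1,\dots,u_N$ be coordinates on $\A^N$, and set
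\[
h=\sum_{j=1}^N\frac{u_j}{t-a_j}.
\]
For a variety $Y$ over $\A^N$, let $\cC_Y$ be the double cover of $Y\times_E\Spec F$ defined by $v^2-v=h$. We call a point of $\cC_Y$ \emph{horizontal} if it lies over the generic point of $\Spec(\kappa(y)\otimes_EF)$ for some $y\in Y$. Since $h$ vanishes at $t=\infty$, the cover is \'etale at every horizontal point.

The following construction is modeled on the deformations of multisections in \cite{GHS03}.

\begin{proposition}\label{prop:join}
Let $P$ be a projective $F$-variety which shares a dense open set $U$ with $X$, and let $s_0,s_1\in U(F)$. There exist an integral variety $Y$, a projective surjection $f\colon Y\to\A^N$, a point $y_0\in Y(E)$ with $f(y_0)=0$, and a rational map $\varphi\colon\cC_Y\dashrightarrow P$ over $F$ such that:
\begin{enumerate}
\item $\varphi$ is defined at every horizontal point;
\item above $y_0$, the map $\varphi$ equals $s_0$ on the sheet $v=0$ and $s_1$ on the sheet $v=1$.
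\end{enumerate}
These properties persist if $Y$ is replaced by an alteration and $y_0$ by any point above it.
\end{proposition}

\begin{proof}
After clearing denominators, the equation $v^2-v=h$ defines a flat family of curves $C_u\subset C\times\P^1$ over $\A^N$. Let $D=\sum_jt^*(a_j)$, which is reduced. The curve $C_0$ is nodal. It consists of the sections $v=0$ and $v=1$ and of the vertical lines over the points of $D$.

Apply Proposition \ref{prop:sections}(2) to $s_0$ and $s_1$, with a common parameter curve $\Gamma$. Over a geometric generic point $\gamma$ of $\Gamma$, define a $C$-morphism $\varphi_0\colon C_0\to\cX$ as follows. On the two sections it is $s_{0,\gamma}$ and $s_{1,\gamma}$. On the line over $c\in D$, it is a very free curve in $\cX_c$ sending $0$ to $s_{0,\gamma}(c)$ and $1$ to $s_{1,\gamma}(c)$.

The bundle $\varphi_0^*T_{\cX/C}$ has no $H^1$ on the vertical lines. The kernel of restriction to these lines is $\bigoplus_is_{i,\gamma}^*T_{\cX/C}(-D)$, which has no $H^1$ either. Thus $H^1(C_0,\varphi_0^*T_{\cX/C})=0$, and the scheme of $C$-morphisms $C_u\to\cX$ is smooth over $\A^N$ at $\varphi_0$ \cite[II.1.7]{Kol96}. The component containing $\varphi_0$ therefore dominates $\A^N$. Let $Y$ be a compactification of this component which is projective over $\A^N$. Since $s_{0,\gamma}$ and $s_{1,\gamma}$ lie generically in $U$, the universal morphism gives a rational map $\varphi\colon\cC_Y\dashrightarrow P$.

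Choose a projective model of $P$ over $C$. Blow up $Y$ so that the closure of the graph of $\varphi$ becomes flat over $Y$, and then normalize $Y$. The fibers of the graph over $Y$ have dimension $1$, so the graph is finite over $\cC_Y$ near every horizontal point. As $\cC_Y$ is normal there, Zariski's main theorem gives (1).

Finally, after a finite cover of $\Gamma$, the point $\varphi_0$ lifts to a rational map $\Gamma\dashrightarrow f^{-1}(0)$. This map extends to $o$ by properness, and we let $y_0$ be the image of $o$. On the sheet $v=i$ over $\Gamma$, the map $\varphi$ agrees generically with the family $s_{i,\gamma}$. Both are defined at the generic point of $C\times\{o\}$, so they agree there. This gives (2), and the last assertion is clear.
\end{proof}

\section{Generic curves}\label{sec:curves}

Starr \cite{Sta06}, following Fried--Jarden \cite[Theorem 21.3.6]{FJ}, restricts a family to a generic curve in its base. We need a version of this step which keeps track of an absolute value. The residue fields may be inseparable over the fields that we use to cut, so it does not suffice to apply Bertini's theorem to them. We adapt instead Zariski's argument \cite{Zar41}.

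\begin{lemma}\label{lem:bertini}
Let $\Omega$ be algebraically closed, and let $F$ be a valued field which is finite over $\Omega(T)$ for $e\ge2$ Gauss variables $T$. Let $M\subset F$ be a finite set of elements of absolute value $1$ containing $T$. Let $c=(c_m)_{m\in M}$ be Gauss variables over $F$, and set $y=\sum c_mm$. Then $\Omega\{c,y\}$ is separably closed in $F\{c\}$.
\end{lemma}

\begin{proof}
Choose distinct $m_0,m_1\in T$. Put $T'=T\setminus\{m_0,m_1\}$ and $w=\sum_{m\ne m_0}c_mm$. If the residue of $w$ were algebraic over $\wt\Omega(c,m_0,T')$, then the residue of each $m$ would be algebraic over $\wt\Omega(m_0,T')$. This is false for $m_1$. Hence $w,m_0,T'$ are Gauss variables over $\Omega(c)$.

Let $E_0\subset F\{c\}$ be a separable extension of $\Omega\{c,y\}$ of degree $\delta$. Replace $c_{m_0}$ by $\nu$ independent Gauss variables $c^{(1)},\dots,c^{(\nu)}$, and let $\Omega'$ be an algebraic closure of the field generated over $\Omega$ by these and the other $c_m$. Let $B$ be the completion of the field $\Frac(F\otimes\Omega')$ of Lemma \ref{lem:base}.

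For each $i$, sending $c_{m_0}$ to $c^{(i)}$ embeds $F\{c\}$ in $B$ and sends $y$ to $y_i=w+c^{(i)}m_0$. Let $E_i$ be the compositum of $\Omega'\{y_i\}$ and the image of $E_0$. It is separable of degree at most $\delta$ over $\Omega'\{y_i\}$. Its residue degree is $\delta$, by Proposition \ref{prop:stable} for $E_0$ and the linear disjointness of $\wt F$ and $\wt\Omega'$.

Put $A=\Omega'\{w,m_0\}$, so that $A=\Omega'\{y_i,y_j\}$ whenever $i\ne j$. The residue fields of $E_i$ and $E_j$ are algebraically independent over the algebraically closed field $\wt\Omega'$, and so they are linearly disjoint. Therefore
\[
[AE_i:A]\le\delta\qquad\text{and}\qquad[AE_iE_j:A]\ge\delta^2.
\]
If $\delta>1$, it follows that the $\nu$ separable extensions $AE_i$ of $A$ are distinct.

On the other hand, a finite extension of $A$ inside $B$ has degree at most $[B:A\{T'\}]$. By Proposition \ref{prop:stable} and Lemma \ref{lem:base}, this number equals $[\wt F(c):\wt\Omega(c,w,m_0,T')]$, which does not depend on $\nu$. So the number of separable extensions of $A$ in $B$ is bounded independently of $\nu$. Taking $\nu$ large gives $\delta=1$.
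\end{proof}

Now let $\Omega$ be algebraically closed with $|\Omega^\times|=\R_{>0}$. Let $F'/F$ be a finite separable extension of finitely generated fields of transcendence degree $e\ge1$ over $\Omega$, and let $M\subset F^\times$ be a finite set of generators of $F$. We call an absolute value $x$ on $F'$, extending that of $\Omega$, \emph{adapted} if some $e$ elements of $M$ are Gauss variables over $\Omega$ of some radii.

Take indeterminates $c=(c_{im})$, for $1\le i\le e$ and $m\in M$, and set
\begin{equation}\label{eq:curve}
y_i=\sum_mc_{im}m,\qquad E=\Omega(c,y_1,\dots,y_{e-1}),\qquad t=y_e.
\end{equation}
By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou83}, the fields $F(c)$ and $F'(c)$ are regular extensions of $E$ of transcendence degree $1$, and $t$ is a separating element. Let $z(x)$ be the extension of $x$ to $F'(c)$ for which the $c_{im}$ are Gauss variables of radii $|m|_x^{-1}$. It depends continuously on $x$.

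\begin{proposition}\label{prop:curve}
Let $x$ be adapted, and let $E'$ be a valued extension of $(E,z(x))$ containing an algebraic closure $\overline E$ of $E$. There is a unique absolute value on $\Frac(F'(c)\otimes_EE')$ which extends $z(x)$ and the absolute value of $E'$, and for which $t$ is Gauss over $E'$. Its residue field is obtained by extension of constants from the one for $E'=\overline E$.
\end{proposition}

\begin{proof}
Rescale the $m$ and the $c_{im}$ by elements of $\Omega$ so that they all have absolute value $1$. The residues of the $c_{im}$ and of $y_1,\dots,y_e$ are algebraically independent over $\wt\Omega$, so $t$ is Gauss over $\overline E$.

Suppose that $e\ge2$, let $c_1$ be the first row of $c$, and let $\Omega_1$ be the algebraic closure of $\Omega(c_1,y_1)$ in $\overline E$. By Lemma \ref{lem:bertini}, the completion of $F'(c_1)$ is linearly disjoint from the separable closure of $\Omega\{c_1,y_1\}$. Hence $z(x)$ has a unique extension to $F'(c_1)\otimes_{\Omega(c_1,y_1)}\Omega_1$ compatible with $\Omega_1$. This field has transcendence degree $e-1$ over $\Omega_1$, and its absolute value is again adapted.

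Repeat this with the rows $2,\dots,e-1$, and apply Lemma \ref{lem:base} for the last row. This proves uniqueness for $E'=\overline E$. The general case, and the description of the residue field, follow from Lemma \ref{lem:base} with $T=\{t\}$.
\end{proof}

\section{Cohomology relative to the boundary of a polydisc}\label{sec:vanishing}

Let $\Lambda$ be a complete discrete valuation ring with uniformizer $\pi$ and finite residue field. Let $E$ be an algebraically closed valued extension of $\Lambda[1/\pi]$. For a projective surjection $f\colon Y\to\A^N_E$ with $Y$ integral, define the compact sets
\[
D(Y)=\{y\in Y^{\an}:\max_j|u_j|_y\le1\},\qquad\partial(Y)=\{y\in Y^{\an}:\max_j|u_j|_y=1\}.
\]
The proof of the next result rests on Berkovich's observation \cite{Ber00} that topological cohomology is the weight zero part of \'etale cohomology. The statement is in the spirit of the theorems of \cite{Bha12} on killing cohomology by proper covers.

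\begin{proposition}\label{prop:vanishing}
If $b<N$, then every class $\beta\in H^b(D(Y),\partial(Y))$ pulls back to zero on some alteration of $Y$.
\end{proposition}

\begin{proof}
\emph{Models.} For a sufficiently large finitely generated $\Lambda$-subalgebra $A$ of the valuation ring of $E$, put $\cA=\A^N_A$. Let $\cY\to\cA$ be the closure of $Y$ in a projective space over $\cA$. Let $Z$ be the closed subset $u_1=\dots=u_N=0$ of the special fiber. Write $D(\cY)$ and $\partial(\cY)$ for the Berkovich generic fibers of the $\pi$-adic completions of $\cY$ and $\cY\setminus Z$. The pair $(D(Y),\partial(Y))$ is the inverse limit of these pairs as $A$ grows. We may therefore assume that $\beta$ comes from $(D(\cY),\partial(\cY))$.

We pass to the maximal unramified extension of $\Lambda$, keeping the action of Frobenius, and fix a prime $\ell\ne p$. For a complex $\cK$ on the generic fiber of a $\Lambda$-scheme, put $\psi\cK=i^*Rj_*\cK$, where $i$ and $j$ are the inclusions of the special and generic fibers. The map from topological to \'etale cohomology and the comparison theorem of \cite[\S5]{Ber94} give a map
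\[
\mathrm{cl}\colon H^b(D(\cY),\partial(\cY))\longrightarrow H^b_Z(\cY_s,\psi\Q_\ell),
\]
which is functorial in $\cY$.

\emph{The class $\mathrm{cl}(\beta)$ vanishes generically.} Put $m=\dim A[1/\pi]$ and $\cK=Rf_*\Q_\ell$, a complex on the generic fiber $\cA_\eta$. By proper base change, the target of $\mathrm{cl}$ is $H^b_{Z_0}(\cA_s,\psi\cK)$. Here $Z_0=\Spec A/\pi$ is the zero section, which has dimension at most $m$.

Nearby cycles are exact for the perverse $t$-structure \cite[\S4]{Ill94}, so $\psi$ is left exact. The functor of sections with support in $Z_0$ is also left exact. Moreover, the cohomology of a complex in ${}^pD^{\ge m+N}(Z_0)$ vanishes in degrees less than $N$ \cite[4.2.4]{BBD}. Hence
\[
H^b_{Z_0}(\cA_s,\psi\,{}^p\tau_{\ge m+N}\cK)=0,
\]
and $\mathrm{cl}(\beta)$ comes from ${}^p\tau_{<m+N}\cK$.

The variety $\cA_\eta$ has dimension $m+N$, and the cohomology sheaves of $\cK$ are generically lisse and lie in degrees $\ge0$. So ${}^p\tau_{<m+N}\cK$ is supported on a proper closed subset $S\subset\cA_\eta$. Let $j'$ be the inclusion of $f^{-1}(\cA_\eta\setminus S)$ in $\cY$. We conclude that $\mathrm{cl}(\beta)$ maps to zero in $H^b_Z(\cY_s,i^*Rj'_*\Q_\ell)$.

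\emph{Weights.} By \cite[Theorem 6.5]{dJ96}, after a finite extension of $\Lambda$ there is an alteration $\cY'\to\cY$ which forms a strictly semistable pair with the preimage of $\cY_s\cup f^{-1}(S)$. We use $Z$ and $j'$ also for their pullbacks to $\cY'$. We claim that the composite
\begin{equation}\label{eq:inj}
H^b(D(\cY'),\partial(\cY'))\longrightarrow H^b_Z(\cY'_s,i^*Rj'_*\Q_\ell)
\end{equation}
is injective.

By \cite[\S5]{Ber99}, the source of \eqref{eq:inj} is the cohomology of the dual complex of $\cY'_s$ relative to that of $\cY'_s\setminus Z$. Consider the Mayer--Vietoris spectral sequence for $H_Z^*(\cY'_s,\Q_\ell)$ attached to the cover by irreducible components. Its bottom row computes this relative cohomology with $\Q_\ell$-coefficients, and has weight $0$. Its other rows have positive weights, because the strata are smooth \cite{Del80}. So the source of \eqref{eq:inj} injects into the weight zero part of $H^b_Z(\cY'_s,\Q_\ell)$. Comparing the cover by components with the cover of $D(\cY')$ by their tubes shows that \eqref{eq:inj} is this injection, followed by the map induced by $\Q_\ell\to i^*Rj'_*\Q_\ell$.

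By absolute purity \cite{Fuj02}, we have $j'_*\Q_\ell=\Q_\ell$, and for $a\ge1$ the sheaf $R^aj'_*\Q_\ell$ is a sum of sheaves $\Q_\ell(-a)$ on strata of the boundary divisor. The cohomology with supports in $Z$ of these last sheaves has weights at least $2$. Hence the map induced by $\Q_\ell\to i^*Rj'_*\Q_\ell$ is injective in weight $0$, which proves the claim.

It follows that $\beta$ pulls back to zero on $\cY'$. A component of $\cY'\times_AE$ dominating $Y$ is the required alteration.
\end{proof}

\section{Fixed points}\label{sec:fixed}

\subsection{The geometric fixed locus}

Let $\Lambda$ be as in Section \ref{sec:vanishing}. Let $R$ be the local ring of a smooth $\Lambda$-scheme at a generic point of its special fiber, and assume that its residue field $k$ is not finite. Let $K=\Frac R$, and let $X$ be a smooth, projective, separably rationally connected $K$-variety. Choose $L,G,P,M_0,\Sigma$ as in Proposition \ref{prop:skeleton}.

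Extend the absolute value of $L$ to $\overline K$, and let $\cG$ be its decomposition group. Let $\Omega_0\subset\overline K$ be the algebraic closure of $\Lambda[1/\pi]$, and let $\cG_0\subset\cG$ be the subgroup fixing $\Omega_0$. We let $H$ be the image of $\cG_0$ in $G$. It is a normal subgroup.

\begin{theorem}\label{thm:acyclic}
The polyhedron $\Sigma^H$ is nonempty and has the rational cohomology of a point.
\end{theorem}

\begin{proof}
\emph{Step 1: a base point.} We consider triples $\Omega\subset K'\subset L'$ of valued fields with the following properties. The field $\Omega\supset\Omega_0$ is algebraically closed, and $K'\supset K$ is of Gauss type over $\Omega$, of positive transcendence degree. The field $L'\supset L$ is Galois over $K'$ with group $H$, acting by isometries. Since $R$ is a localization of a smooth $\Lambda$-algebra, one such triple is
\[
\Omega_0\subset(L\Omega_0)^H\subset L\Omega_0.
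\]

By Lemma \ref{lem:base}, we can enlarge $\Omega$ so that $|\Omega^\times|=\R_{>0}$. Next apply Proposition \ref{prop:curve} to $L'/K'$ and extend constants to $\overline E$. In both operations, uniqueness shows that $H$ still acts by isometries. We obtain a triple in which $K'$ is the function field of a curve over $\Omega$.

By Proposition \ref{prop:sections}(1), there is a point $s_1\in X(K')$ in the open set shared by $X$ and $P$. It defines an $H$-fixed point of $P_{L'}^{\an}$, so $x_1=r(s_1)$ lies in $\Sigma^H$. It remains to show that the identity of $\Sigma^H$ and the constant map with value $x_1$ agree on cohomology. Fix an integer $N>\dim\Sigma$ and a class $\alpha\in H^b(\Sigma^H)$, with $b<N$.

\emph{Step 2: a curve carrying all of $\Sigma^H$.} Put $F=K'(X)$ and $F'=L'(X)$, and let $s_0\in X(F)$ be the generic point. Let $M\subset F^\times$ be a finite set of generators containing $M_0$ and a Gauss variable of $K'$ over $\Omega$. By Proposition \ref{prop:skeleton}(2), every $x\in\Sigma^H$ is an adapted, $H$-invariant absolute value on $F'$. Define $E$, $t$, and $z(x)$ by \eqref{eq:curve}.

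Adjoin indeterminates $a=(a_1,\dots,a_N)$, and extend $z(x)$ to $F'(c,a)$ by making them Gauss variables. Let $E_1$ be an algebraic closure of $E(a)$. Let $\Theta$ be the space of pairs $(x,z)$, where $x\in\Sigma^H$ and $z$ is an absolute value on $E_1$ agreeing with $z(x)$ on $E(a)$. It is compact, and it is an inverse limit of spaces having $\Sigma^H$ as a quotient by a finite group. Hence
\begin{equation}\label{eq:transfer}
H^b(\Sigma^H)\longrightarrow H^b(\Theta)\quad\text{is injective.}
\end{equation}

Let $C$ be the curve over $E_1$ with function field $F_1=\Frac(F(c)\otimes_EE_1)$. The curve $C$, the function $t$, and the variety $X_{F_1}$ are defined over $\overline E$, while the $a_j$ are transcendental over $\overline E$. So Proposition \ref{prop:join} applies to $s_0$ and $s_1$, and it provides $Y$, $y_0$, and $\varphi$.

Let $D$ be the space of triples $(x,z,y)$, where $(x,z)\in\Theta$ and $y\in Y^{\val}$ extends $z$ and satisfies $\max|u_j|_y\le1$. Let $\partial\subset D$ be the subset where equality holds. Both spaces are compact, and the fiber of $(D,\partial)$ over $(x,z)$ is the pair $(D(Y),\partial(Y))$ of Section \ref{sec:vanishing}.

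\emph{Step 3: two maps which agree on the boundary.} Let $\widehat D$ be the space of pairs $(x,w)$, where $x\in\Sigma^H$ and $w\in(\cC_Y\otimes_{K'}L')^{\val}$ satisfies these conditions:
\begin{itemize}
\item $w$ restricts to $z(x)$ on $F'(c,a)$;
\item $|u_j|_w\le1$ for all $j$;
\item $t$ is a Gauss variable over the residue field of the image of $w$ in $Y$.
\end{itemize}
These conditions are closed. Also, $Y$ is projective over $\A^N$, and $F_1$ is algebraic over $F(c,a)$. Thus $\widehat D$ is compact. It maps continuously to $D$, and we determine the fibers of this map.

Let $(x,z,y)\in D$, and let $E'$ be the residue field of the point of $Y$ underlying $y$, with its absolute value. Proposition \ref{prop:curve} gives a unique absolute value on $\Frac(F'(c)\otimes_EE')$, and we let $B$ be the completion. The fiber over $(x,z,y)$ is the set of maximal ideals of $B[v]/(v^2-v-h)$. Since the residues of the $a_j$ are distinct, we have $|h|=\max|u_j|_y$.

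If $(x,z,y)\notin\partial$, then $|h|<1$. By Hensel's lemma the fiber has two points, one with $|v|<1$ and one with $|v-1|<1$.

If $(x,z,y)\in\partial$, then the residue $\wt h$ has a simple pole at $t=\wt a_j$ for some $j$. In every characteristic, the equation $v^2-v=\wt h$ then defines a separable quadratic extension of $\wt E'(t)$ which is ramified at $\wt a_j$. By Proposition \ref{prop:curve}, the extension $\wt B/\wt E'(t)$ is defined over the residue field of $\overline E$, over which $\wt a_j$ is transcendental. Its maximal separable subextension is therefore unramified at $\wt a_j$. So $v^2-v-h$ is irreducible over $B$, and the fiber has one point.

It follows that $\widehat D$ is the union of the closed sets $D_0=\{|v-1|=1\}$ and $D_1=\{|v|=1\}$. Each maps bijectively, hence homeomorphically, onto $D$, and they meet exactly over $\partial$. The group $H$ acts on $\widehat D$ over $D$ and preserves $D_0$ and $D_1$, so it acts trivially.

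Every point of $\widehat D$ lies over a horizontal point of $\cC_Y$. Thus $\varphi$ gives a continuous $H$-equivariant map $\widehat D\to P_{L'}^{\an}$, whose image consists of $H$-fixed points. Composing with $r$ and restricting to $D_0$ and $D_1$, we get continuous maps
\[
g_0,g_1\colon D\longrightarrow\Sigma^H\qquad\text{with}\qquad g_0|_\partial=g_1|_\partial.
\]
By excision on $\widehat D$, the class $g_0^*\alpha-g_1^*\alpha$ is the image of a class $\beta\in H^b(D,\partial)$.

\emph{Step 4: conclusion.} Consider the alterations of $Y$ with function field in a fixed algebraic closure of $E_1(Y)$. They form a cofiltered system, and we let $(D^+,\partial^+)$ be the inverse limit of the corresponding pairs. By Proposition \ref{prop:vanishing}, the fibers of $(D^+,\partial^+)$ over $\Theta$ have no cohomology in degrees less than $N$. The Leray spectral sequence gives $H^b(D^+,\partial^+)=0$. After replacing $Y$ by an alteration and lifting $y_0$, we therefore have $\beta=0$, and so $g_0^*\alpha=g_1^*\alpha$.

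The point $y_0\in Y(E_1)$ defines a section $\Theta\to D$. On this section, $D_0$ is the sheet $v=0$, where $\varphi$ is the generic point $s_0$. Hence $g_0$ restricts to the map $(x,z)\mapsto r(x)=x$. Similarly, $D_1$ is the sheet $v=1$, and $g_1$ restricts to the constant map with value $x_1$. By \eqref{eq:transfer}, the class $\alpha$ equals its pullback under the constant map.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $R$ is complete. We first reduce to the setting of Theorem \ref{thm:acyclic}.

The extension $\Lambda\subset R$ has ramification index $1$, and its extensions of residue fields and of fraction fields are separable. By N\'eron desingularization \cite[\S3.6]{BLR}, the ring $R$ is a filtered colimit of smooth $\Lambda$-algebras. So $\cX$ descends to a proper scheme over an integral smooth $\Lambda$-algebra $A$. By openness, we may assume that its generic fiber is smooth, projective, and separably rationally connected.

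Let $\mathfrak p\in\Spec A$ be the image of the closed point of $R$, and let $\pi,x_1,\dots,x_m$ be regular parameters at $\mathfrak p$. Let $R_0$ be the localization at $(\pi)$ of
\[
A_{\mathfrak p}[x_1/\pi,\dots,x_m/\pi,T],
\]
where $T$ is an indeterminate. Then $R_0$ is the local ring of a smooth $\Lambda$-scheme at a generic point of its special fiber. Its residue field is a nontrivial purely transcendental extension of $\kappa(\mathfrak p)$. A geometrically irreducible subvariety of the special fiber over $R_0$ has a geometrically irreducible image in the fiber at $\mathfrak p$. The base change of this image to $k\supset\kappa(\mathfrak p)$ is then a subvariety as required. We may thus replace $R$ by $R_0$ and use the notation of Theorem \ref{thm:acyclic}, with $X=\cX_K$.

Since $R$ is a localization of a smooth $\Lambda$-algebra, the residue field of $K\Omega_0$ is $k\overline{\F}_p$. Hence $\cG_0$ surjects onto $\Gal(k^{\mathrm{sep}}/k\overline{\F}_p)$. Choose $\sigma\in\cG$ lifting a topological generator of $\Gal(k\overline{\F}_p/k)$. Then $\sigma$ normalizes $H$, and so it acts on the finite polyhedron $\Sigma^H$. By Theorem \ref{thm:acyclic},
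\[
\sum_b(-1)^b\operatorname{tr}\bigl(\sigma\mid H^b(\Sigma^H)\bigr)=1.
\]
The Lefschetz fixed point theorem gives a point $x\in\Sigma^H$ fixed by $\sigma$.

Apply Proposition \ref{prop:skeleton} with $L'=\overline K$. It shows that $x$ is an absolute value on $\overline K(X)$ which is invariant under the closed subgroup of $\cG$ generated by $\cG_0$ and $\sigma$. This subgroup surjects onto $\Gal(k^{\mathrm{sep}}/k)$. Since $\cX$ is proper, $x$ has a center on $\cX_{\overline k}$. The closure of this center is irreducible and stable under $\Gal(k^{\mathrm{sep}}/k)$. Its image in $\cX_k$ is therefore a geometrically irreducible closed subvariety. \qed

\subsection{Proof of Corollary \ref{cor:pac}}

Over a perfect field, a reduced and geometrically irreducible variety is geometrically integral. So Part (1) follows from Theorem \ref{thm:main} and the definition of a PAC field.

For Part (2), we use the lifting argument of \cite{Sta06}. The lifts of $f_1,\dots,f_s$ to the ring of Witt vectors $W(k)$ are Zariski dense among all tuples of forms of the same degrees. We can therefore choose lifts which define a smooth complete intersection over $W(k)[1/p]$. Since $\sum\deg f_i\le n$, this variety is a point or a Fano variety, and so it is rationally connected \cite{Cam92,KMM92}. The ring $W(k)$ is prime regular, so Part (1) applies. \qed

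\begin{thebibliography}{KMM92}

\bibitem[Ax68]{Ax68} J. Ax, \emph{The elementary theory of finite fields}, Ann. of Math. (2) \textbf{88} (1968), 239--271.

\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Ber94]{Ber94} V. Berkovich, \emph{Vanishing cycles for formal schemes}, Invent. Math. \textbf{115} (1994), 539--571.

\bibitem[Ber99]{Ber99} V. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. \textbf{137} (1999), 1--84.

\bibitem[Ber00]{Ber00} V. Berkovich, \emph{An analog of Tate's conjecture over local and finitely generated fields}, Internat. Math. Res. Notices (2000), 665--680.

\bibitem[BGR84]{BGR} S. Bosch, U. G\"untzer, and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[Bha12]{Bha12} B. Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. \textbf{148} (2012), 1757--1786.

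\bibitem[BLR90]{BLR} S. Bosch, W. L\"utkebohmert, and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Cam92]{Cam92} F. Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992), 539--545.

\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[dJ97]{dJ97} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997), 599--621.

\bibitem[dJS03]{dJS03} A. J. de Jong and J. Starr, \emph{Every rationally connected variety over the function field of a curve has a rational point}, Amer. J. Math. \textbf{125} (2003), 567--580.

\bibitem[Esn06]{Esn06} H. Esnault, \emph{Deligne's integrality theorem in unequal characteristic and rational points over finite fields}, Ann. of Math. (2) \textbf{164} (2006), 715--730.

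\bibitem[FJ05]{FJ} M. Fried and M. Jarden, \emph{Field arithmetic}, 2nd ed., Springer, 2005.

\bibitem[Fuj02]{Fuj02} K. Fujiwara, \emph{A proof of the absolute purity conjecture (after Gabber)}, Adv. Stud. Pure Math. \textbf{36} (2002), 153--183.

\bibitem[GHS03]{GHS03} T. Graber, J. Harris, and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[HX09]{HX09} A. Hogadi and C. Xu, \emph{Degenerations of rationally connected varieties}, Trans. Amer. Math. Soc. \textbf{361} (2009), 3931--3949.

\bibitem[Ill94]{Ill94} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque \textbf{223} (1994), 9--57.

\bibitem[Jou83]{Jou83} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.

\bibitem[Kar24]{Kar24} K. Kartas, \emph{On geometrically $C_1$ fields}, arXiv:2407.19986.

\bibitem[KMM92]{KMM92} J. Koll\'ar, Y. Miyaoka, and S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

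\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol07]{Kol07} J. Koll\'ar, \emph{A conjecture of Ax and degenerations of Fano varieties}, Israel J. Math. \textbf{162} (2007), 235--251.

\bibitem[Sta06]{Sta06} J. Starr, \emph{Degenerations of rationally connected varieties and PAC fields}, arXiv:math/0602649.

\bibitem[Sta17]{Sta17} J. Starr, \emph{Rationally simply connected varieties and pseudo algebraically closed fields}, arXiv:1704.02932.

\bibitem[Zar41]{Zar41} O. Zariski, \emph{Pencils on an algebraic variety and a new proof of a theorem of Bertini}, Trans. Amer. Math. Soc. \textbf{50} (1941), 48--70.

\end{thebibliography}

\end{document}
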